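\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}\newcommand{\cN}{\mathcal N}\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}\newcommand{\cD}{\mathcal D}
\newcommand{\1}{\mathbf 1}\newcommand{\ee}{\mathrm e}\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\no}[1]{{:}#1{:}}
\newcommand{\cGB}{c_{\rm GB}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\dist}{dist}

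\begin{document}

\title[The Gell-Mann--Brueckner term in density functional theory]
{The Gell-Mann--Brueckner term in the high-density expansion of the Levy--Lieb functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Levy--Lieb functional of Coulomb-interacting electrons on the
three-dimensional torus up to an error $o(N\log N)$, for densities $N\rho$ with an arbitrary
smooth positive profile $\rho$. The Hartree, Thomas--Fermi and Dirac terms are followed by a
correlation term $-\cGB N\log N$. Its coefficient is the one predicted by Macke and by
Gell-Mann and Brueckner for the uniform gas, and it does not depend on $\rho$. Thus the local
density approximation is asymptotically exact for the correlation energy, and correlation
dominates the gradient and shell corrections to the kinetic energy.

For the uniform gas all our estimates are uniform in the volume. This proves the logarithmic
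term of the Gell-Mann--Brueckner formula in the thermodynamic limit, with no mean-field
scaling of the interaction.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Density functional theory (DFT) describes a system of electrons through one universal
functional of the density, defined by Levy \cite{Levy} and Lieb \cite{Lieb}. Most
approximations to it start from the local density approximation (LDA), which uses the energy
of the uniform electron gas at each point of space. The LDA is known to be correct to leading
order for slowly varying densities \cite{LLS}. Much less is known about the terms that follow.

A natural test is to fix a density profile $\rho$ and let the number $N$ of particles grow.
For non-interacting fermions in one dimension, Carvalho Corso and Garrigue \cite{CG} recently
gave sharp estimates in this regime. They found that the Thomas--Fermi energy is accurate up to
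a term of order $N$, in which gradient and shell effects appear. For electrons, the corresponding
question is what separates the Thomas--Fermi energy from the terms of order $N$ in three
dimensions, with the Coulomb interaction switched on.

Physics offers an answer. After Dirac's exchange energy, which has order $N^{4/3}$, there should
be a correlation energy of order $N\log N$. For the uniform gas it was computed by Macke
\cite{Macke} and by Gell-Mann and Brueckner \cite{GB}, who resummed a perturbation series with
divergent terms. Their logarithm is built into the standard parametrizations of the LDA, and it
is expected to govern large inhomogeneous systems as well \cite{KR,BCGP}. Rigorous results on
the uniform gas either stop at the Dirac term \cite{GS} or require an interaction that is weakened
as $N$ grows \cite{CHN2,CHN3}. The aim of this paper is to establish the logarithmic term for the
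full Coulomb interaction and for inhomogeneous densities.

\subsection{Main contributions}
\begin{enumerate}
\item We prove a four-term expansion of the Levy--Lieb functional at the density $N\rho$, with
error $o(N\log N)$. It holds for both the pure-state and the mixed-state functional.
\item We prove the same expansion for the ground-state energy of the uniform gas, uniformly in
the volume, and hence in the thermodynamic limit.
\item We deduce that the correlation functional of Kohn--Sham theory is asymptotic to its LDA.
\end{enumerate}

\section{Main results}

Let $\Lambda=(\R/L\Z)^3$ with $L\ge1$, and let $\Lambda^*=(2\pi/L)\Z^3$. The periodic Coulomb
potential and the Hartree energy are
\[
w(x)=\frac1{|\Lambda|}\sum_{0\ne p\in\Lambda^*}\frac{4\pi}{|p|^2}\ee^{ip\cdot x},
\qquad D(n)=\frac12\iint w(x-y)n(x)n(y)\dd x\dd y .
\]
We fix the number $q\geq1$ of spin states and consider
\[
H_N=\sum_{j=1}^N-\Delta_j+\sum_{i<j}w(x_i-x_j)\qquad\text{on }\bigwedge^NL^2(\Lambda;\C^q).
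\]
The Levy--Lieb functional $F_{\rm LL}(n)$ is the infimum of $\langle\Psi,H_N\Psi\rangle$ over
normalized $\Psi$ with one-particle density $n$. The Lieb functional $F_{\rm L}(n)\le F_{\rm LL}(n)$
is the infimum over mixed states with density $n$. We set
\[
c_{\rm TF}=\frac35\Big(\frac{6\pi^2}{q}\Big)^{2/3},\qquad
c_{\rm D}=\frac34\Big(\frac{6}{\pi q}\Big)^{1/3},\qquad
\cGB=\frac{q\,(1-\log2)}{12\pi^2}.
\]

\subsection{High-density expansions}

\begin{theorem}[Expansion at a fixed density profile]\label{thm:profile}
Let $L=1$ and let $\rho\in C^\infty(\Lambda)$ be strictly positive with $\int\rho=1$. Let $F$ be
$F_{\rm LL}$ or $F_{\rm L}$. Then, as $N\to\infty$,
\[
F(N\rho)=N^2D(\rho)+c_{\rm TF}N^{5/3}\!\int\rho^{5/3}-c_{\rm D}N^{4/3}\!\int\rho^{4/3}
-\cGB N\log N+o(N\log N).
\]
\end{theorem}

\begin{theorem}[Uniform electron gas]\label{thm:gas}
Let $E(N,L)$ be the lowest eigenvalue of $H_N$ and let $\bar n=N/L^3$. Then, as $\bar n\to\infty$,
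\[
\frac{E(N,L)}{L^3}=c_{\rm TF}\bar n^{5/3}-c_{\rm D}\bar n^{4/3}-\cGB\,\bar n\log\bar n+o(\bar n\log\bar n),
\]
uniformly in $L\ge1$. In particular, the expansion holds for the upper and lower limits of
$E(N,L)/L^3$ as $L\to\infty$ with $N/L^3\to\bar n$.
\end{theorem}

\begin{remark}[Units]
In our units one Hartree equals $1/2$, and the Wigner--Seitz radius $r_s$ is proportional to
$\bar n^{-1/3}$. For $q=2$ the third term in Theorem~\ref{thm:gas} is therefore, to leading order,
$\pi^{-2}(1-\log 2)\log r_s\approx0.0311\log r_s$ Hartree per electron. This is the value in
\cite{Macke,GB}.
\end{remark}

\begin{remark}[What is not proved]
We do not identify the term of order $N$. It should contain the constant term of \cite{GB} together
with gradient and shell corrections. Our results also do not cover atoms, whose densities are neither
smooth nor bounded below, and which follow a different scaling.
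\end{remark}

\subsection{Applications to density functional theory}

For a one-body operator $\gamma$ let $X(\gamma)=\frac12\iint w(x-y)|\gamma(x,y)|^2\dd x\dd y$. Let
\[
T_{\rm L}(n)=\min\{\Tr(-\Delta\gamma):0\le\gamma\le1,\ \rho_\gamma=n\},
\]
and let $\gamma_n$ be any minimizer. The exchange and correlation energies of Kohn--Sham theory are
\[
E_{\rm x}(n)=-X(\gamma_n),\qquad E_{\rm c}(n)=F(n)-T_{\rm L}(n)-D(n)-E_{\rm x}(n).
\]

\begin{corollary}[Correlation energy]\label{cor:corr}
Under the assumptions of Theorem~\ref{thm:profile},
\[
E_{\rm x}(N\rho)=-c_{\rm D}N^{4/3}\!\int\rho^{4/3}+o(N\log N),\qquad
\lim_{N\to\infty}\frac{E_{\rm c}(N\rho)}{N\log N}=-\cGB .
\]
\end{corollary}

\begin{remark}[Accuracy of the LDA]
Write $e(\bar n)$ for the upper or the lower limit in Theorem~\ref{thm:gas}. The two theorems together give
\[
F(N\rho)=D(N\rho)+\int e(N\rho(x))\dd x+o(N\log N).
\]
The proof also shows that $T_{\rm L}(N\rho)$ differs from its Thomas--Fermi value by $O(N)$.
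Correlation therefore exceeds the gradient and shell corrections to the kinetic energy by a logarithm.
\end{remark}

\subsection{Outline of the proofs}

Let $k$ denote the mean Fermi momentum. The logarithm is produced by pairs of particle--hole
excitations whose momentum transfer lies between the screening scale $k^{1/2}$ and $k$. Each dyadic
range of transfers contributes an energy of order $N$.

In Section~\ref{sec:conformal} we pass to the metric $\rho^{2/3}\mathrm dx^2$, in which the density is
constant. Classical spectral asymptotics then give a Slater determinant whose kinetic and exchange
energies have their local values up to $O(N)$. Section~\ref{sec:excitations} collects estimates on
excitations above the Fermi sea. Its main point is that each excitation may be charged an energy $Ck$
at a total cost of only $O(N)$.

The lower bound is proved in Section~\ref{sec:lower} by completing squares twice. The first square
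removes every part of the interaction except the creation and annihilation of two particle--hole pairs.
The second replaces that part by its second-order energy, which we evaluate by freezing the density
locally. No bosonic approximation is made.

The upper bound is proved in Section~\ref{sec:upper}. We use boxes slightly smaller than the screening
length. Such a box supports almost all the relevant momentum transfers, yet contains an excitation only
with small probability. First-order perturbation theory for the state is then accurate in each box. A
final change of variables gives the trial state exactly the density $N\rho$.

\subsection{Connection with previous works}

\subsubsection*{Density functionals}
The Thomas--Fermi limit of the Levy--Lieb functional was studied in \cite{GN}, and the LDA for slowly
varying densities in \cite{LLS}. The Dirac term was derived for atoms and molecules by Bach \cite{Bach},
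and for the uniform gas by Graf and Solovej \cite{GS}. The error bound in \cite{GS} is
$O(\bar n^{4/3-\delta})$ for a small $\delta$, which is far larger than the correlation energy. Our conformal
change of metric plays the role of the cumulative-mass coordinate of \cite{CG}, and
\eqref{eq:weighted} below is a version of their weighted inequality. The kinetic estimates of
Section~\ref{sec:conformal} are only tools here; see \cite{Grad} for the gradient expansion of the kinetic
energy on the torus.

\subsubsection*{Correlation energies}
In the mean-field regime on a fixed torus, the correlation energy of the homogeneous gas was obtained for
regular potentials in \cite{HPR,BNPSS,CHN1}. The closest results to ours are those of Christiansen, Hainzl
and Nam \cite{CHN2,CHN3}. They treat the Coulomb potential multiplied by $k^{-1}$, and in that regime they
also identify the term after the logarithm. With their coupling the screening length is comparable to the
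size of the torus. In Theorem~\ref{thm:profile} it has order $N^{-1/6}$, and in Theorem~\ref{thm:gas} the
volume is arbitrary. I am not aware of an earlier proof of the logarithmic term for the unscaled
interaction, or for a non-constant density.

Two ideas in the lower bound have close precedents. Completing a square with cubic operators, and then
bounding a product of these by anticommuting its factors, is the method of Giacomelli, Hainzl, Nam and
Seiringer for the dilute Fermi gas \cite{GHNS}; see also \cite{Has}. Controlling excitations by the kinetic
energy relative to a Fermi sea is the theme of \cite{FLLS}.

\section{Conformal geometry and the reference determinant}\label{sec:conformal}

We treat two cases at once:
\begin{enumerate}[label=(\Roman*)]
\item $L=1$ and $\rho$ is as in Theorem~\ref{thm:profile};
\item $L\ge1$ and $\rho\equiv1$.
\end{enumerate}
Set
\[
\kappa=\rho^{1/3},\qquad k=\Big(\frac{6\pi^2N}{q|\Lambda|}\Big)^{1/3},\qquad
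n=\frac{N}{|\Lambda|}\rho=\frac{q\,k^3\kappa^3}{6\pi^2},\qquad h=-\Delta-k^2\kappa^2 .
\]
Implicit constants may depend on $\rho$ and $q$, but not on $N$ or $L$. All limits are taken as $k\to\infty$,
uniformly in $L$. Note that $N\asymp k^3|\Lambda|$. Spin indices are suppressed, but they are summed in traces,
densities and products of fields. For operators, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and
Hilbert--Schmidt norms.

For an even function $v$ put
\[
W_v=\sum_{i<j}v(x_i-x_j)-\sum_j(v*n)(x_j)+\frac12\iint v(x-y)n(x)n(y)\dd x\dd y ,
\]
and define
\[
H=\sum_{j=1}^Nh_j+W_w,\qquad
\mathcal E=-\frac25k^2\!\int\kappa^2n-c_{\rm D}\!\int n^{4/3}-3\cGB N\log k .
\]
The main results follow from the next two propositions.

\begin{proposition}[Lower bound]\label{prop:lower}
We have $H\ge\mathcal E-o(N\log k)$.
\end{proposition}

\begin{proposition}[Upper bound]\label{prop:upper}
There is a normalized $N$-particle state $\Psi$ with $\langle\Psi,H\Psi\rangle\le\mathcal E+o(N\log k)$.
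In case {\rm(I)} it can be chosen with density exactly $n$.
\end{proposition}

We write $v\circ A$ for the operator with kernel $v(x-y)A(x,y)$, and $X_v$ for the exchange energy with $w$
replaced by $v$. For $0<s\le1$ let $w^s=\ee^{s\Delta}w$. Then $\|w-w^s\|_{L^1}\le8\pi s$, and
\begin{equation}\label{eq:ws}
w^s\circ A=\frac1{|\Lambda|}\sum_p\widehat{w^s}(p)\,\ee^{ip\cdot x}A\ee^{-ip\cdot x},\qquad
\frac1{|\Lambda|}\sum_p\widehat{w^s}(p)\lesssim s^{-1/2}.
\end{equation}
Together with Schur's test, this gives
\begin{equation}\label{eq:schur}
\|w\circ A\|\lesssim s^{-1/2}\|A\|+s\sup_{x,y}|A(x,y)| .
\end{equation}

\subsection{Spectral asymptotics}

Let $\cA=\kappa^{-1}(-\Delta)\kappa^{-1}$, so that
\[
h=\kappa(\cA-k^2)\kappa .
\]
Multiplication by $\kappa^{-3/2}$ turns $\cA$ into the conformal Laplacian of the metric
$g=\kappa^2\mathrm dx^2$. Let $r=r(x,y)$ be the $g$-distance. We use two classical facts about the scalar
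operator $\cA$.

The first is the local Weyl law with derivatives \cite{Hor}, \cite[\S1.8]{SV}. For $\lambda\ge1$ and
$|\alpha|,|\beta|\le1$,
\begin{equation}\label{eq:weyl}
\partial_x^\alpha\partial_y^\beta\1(\cA\le\lambda^2)(x,y)\big|_{y=x}
=\int_{|\xi|\le\lambda\kappa(x)}(i\xi)^\alpha(-i\xi)^\beta\frac{\mathrm d\xi}{(2\pi)^3}
+O(\lambda^{2+|\alpha|+|\beta|}).
\end{equation}
In particular, for $\lambda\geq0$,
\begin{equation}\label{eq:window}
\1(|\sqrt\cA-\lambda|\le1)(x,x)\lesssim(1+\lambda)^2 .
\end{equation}

The second is Hadamard's form of the wave kernel \cite[Ch.~4]{Fr}. There is $t_0>0$ such that, for $0<t\le t_0$,
\begin{equation}\label{eq:hadamard}
\frac{\sin t\sqrt\cA}{\sqrt\cA}(x,y)=\frac{\vartheta(x,y)}{4\pi r}\,\delta(t-r)+\1_{r<t}\,U(t,x,y),
\end{equation}
where $\vartheta$ and $U$ are smooth and $\vartheta(x,x)=\kappa(x)^3$. In case (II) both facts hold uniformly
in $L$, by counting lattice points and by Kirchhoff's formula.

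Let $P_*$ be the projection onto the first $N$ eigenfunctions of $\cA$ in $L^2(\Lambda;\C^q)$. In case (II)
we take these to be plane waves. By \eqref{eq:weyl},
\begin{equation}\label{eq:sandwich}
\1(\cA\le(k-C)^2)\le P_*\le\1(\cA\le(k+C)^2).
\end{equation}
Let $n_*$ be the density of $P_*$ and let $\tau_*=\operatorname{Re}\sum_j\overline{\nabla\phi_j}\otimes\nabla\phi_j$,
where the $\phi_j$ are its orbitals. Then \eqref{eq:weyl} and \eqref{eq:sandwich} give
\begin{equation}\label{eq:local}
n_*=n+O(k^2),\qquad \nabla n_*=O(k^3),\qquad \tau_*=\tfrac15k^2\kappa^2n\,I+O(k^4).
\end{equation}

\subsection{Kinetic and exchange energy}

\begin{lemma}[Reference determinant]\label{lem:ref}
Both $-\Tr h_-$ and $\Tr hP_*$ are equal to $-\frac25k^2\int\kappa^2n+O(N)$. Moreover,
$X(P_*)=c_{\rm D}\int n^{4/3}+O(N)$.
\end{lemma}

\begin{proof}
Choose an even Schwartz function $\sigma$ with $\hat\sigma\in C_c^\infty(-t_0,t_0)$ and $\hat\sigma=1$ near $0$.
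Put $S_\lambda=(\1_{[-\lambda,\lambda]}*\sigma)(\sqrt\cA)$ and $f(t)=\hat\sigma(t)\sin(\lambda t)/(\pi t)$. Then
\[
S_\lambda=\int_\R f(t)\cos t\sqrt\cA\dd t=-2\int_0^\infty f'(t)\frac{\sin t\sqrt\cA}{\sqrt\cA}\dd t .
\]
We insert \eqref{eq:hadamard} and integrate by parts in the term containing $U$. The kernel of $S_\lambda$
vanishes for $r\geq t_0$, and otherwise
\begin{equation}\label{eq:kernel}
S_\lambda(x,y)=\vartheta(x,y)\hat\sigma(r)\,\mathsf p_\lambda(r)+O\Big(\frac\lambda{1+\lambda r}\Big),\qquad
\mathsf p_\lambda(r)=\frac{\sin\lambda r-\lambda r\cos\lambda r}{2\pi^2r^3}.
\end{equation}

\textbf{Step 1: kinetic energy.}
Let $a=\cA-k^2$ and $\varphi(\mu)=(k^2-\mu^2)_+$. All moments of $\sigma$ of positive order vanish, so
$|\varphi-\varphi*\sigma|(\mu)\lesssim k(1+|\mu-k|)^{-5}$ for $\mu\ge0$. Also
$(\varphi*\sigma)(\sqrt\cA)=2\int_0^k\lambda S_\lambda\dd\lambda$. By \eqref{eq:window} and \eqref{eq:kernel},
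the scalar kernel of $a_-$ on the diagonal is $k^5\kappa^3/(15\pi^2)+O(k^3)$. Hence
$\Tr\kappa^2a_-=\frac25k^2\int\kappa^2n+O(N)$.

Since $h\ge-\kappa a_-\kappa$, we have
\begin{equation}\label{eq:weighted}
-\Tr\kappa^2a_-\le-\Tr h_-\le\Tr hP_* .
\end{equation}
On the other hand, $h=\frac12(\kappa^2a+a\kappa^2)+\kappa^{-2}|\nabla\kappa|^2$, and
$\|aP_*+a_-\|_1\lesssim N$ by \eqref{eq:window} and \eqref{eq:sandwich}. So the two outer terms of
\eqref{eq:weighted} differ by $O(N)$.

\textbf{Step 2: exchange energy.}
By \eqref{eq:window} and \eqref{eq:sandwich}, $\|P_*-S_k\|_1\lesssim k^2|\Lambda|$. By \eqref{eq:schur} with
$s=k^{-2}$, $\|w\circ(P_*+S_k)\|\lesssim k$. Therefore $X(P_*)=X(S_k)+O(N)$.

For $r\le t_0$ we have $w(x-y)=\kappa(x)/r+O(1)$, and $\vartheta^2\dd x\dd y$ equals $1+O(r)$ times the product of
the Riemannian volume elements. We use normal coordinates at $x$, together with
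\[
|\mathsf p_k|\lesssim\frac{k^3}{(1+kr)^2},\qquad\int_{\R^3}\mathsf p_k^2\lesssim k^3,\qquad
\int_{\R^3}\frac{\mathsf p_k^2}{r}=\frac{k^4}{4\pi^3}.
\]
This gives $X(S_k)=\frac{qk^4}{8\pi^3}\int\kappa^4+O(N)$, which is the claim.
\end{proof}

\section{Excitations above the Fermi sea}\label{sec:excitations}

Let $P=\1(h<0)$, $P^\perp=1-P$ and $\omega=|h|+k$. Define
\[
G_t^-=P\ee^{-t\omega},\qquad G_t^+=P^\perp\ee^{-t\omega},\qquad m(t)=\ee^{-tk/2}\min\{k^3,k/t\}.
\]
We will use
\begin{equation}\label{eq:m}
\int_0^\infty m\lesssim k\log k,\qquad\int_0^\infty m^2\lesssim k^4,\qquad
\int_0^\infty\sqrt{m(t)/t}\dd t\lesssim\sqrt k\log k .
\end{equation}
For a function $f$ on $\Lambda$, set $K_f=P^\perp fP$ and $K_f(t)=\ee^{-t\omega}K_f\ee^{-t\omega}$.

\subsection{One-particle estimates}

\begin{lemma}[Density of states]\label{lem:dos}
For $E\ge k$ we have $\1(|h|\le E)(x,x)\lesssim kE+E^{3/2}$. Consequently,
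\begin{equation}\label{eq:G}
G_t^-(x,x)\lesssim m(t),\qquad G_t^+(x,x)\lesssim m(t)+t^{-3/2}\1_{t\le k^{-2}} .
\end{equation}
If $f$ has frequencies $|p|\le R$, where $R\ge1$, then
\begin{equation}\label{eq:fsum}
\|K_f\|_2^2\lesssim k^2R\,\|f\|_{L^2}^2,\qquad
\Tr K_f^*(\omega K_f+K_f\omega)\lesssim k^3R^2\|f\|_{L^2}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ be a normalized function in the range of $\1(|h|\le E)$. Then
$\|(\cA-k^2)\kappa\phi\|=\|\kappa^{-1}h\phi\|\lesssim E$. By Cauchy--Schwarz and \eqref{eq:window},
\[
|\phi(x)|^2\lesssim E^2\big((\cA-k^2)^2+E^2\big)^{-1}(x,x)\lesssim kE+E^{3/2}.
\]
The supremum over $\phi$ gives the first claim. The bounds \eqref{eq:G} follow from it, since $h\ge-Ck^2$.

For \eqref{eq:fsum} we may assume that $f$ is real. The commutator identity $[f,[h,f]]=2|\nabla f|^2$ yields
\[
\Tr K_f^*(|h|K_f+K_f|h|)=\int\rho_P|\nabla f|^2\lesssim k^3R^2\|f\|_{L^2}^2 .
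\]
Separating the states of $P$ with $|h|\le E$ from the others, we get
$\|K_f\|_2^2\lesssim(kE+k^3R^2/E)\|f\|_{L^2}^2$. Now take $E=kR$.
\end{proof}

Let $k_x=k\kappa(x)$, and let $h_x=-\Delta-k_x^2$ be the operator frozen at the point $x$.
Lemma~\ref{lem:dos} also applies to $h_x$, uniformly in $x$.

\begin{lemma}[Freezing the density]\label{lem:freeze}
Let $\varphi$ be continuous on $\R\setminus\{0\}$, with $|\varphi(\lambda)|\le C\ee^{-|\lambda|}$. For every
$\eta>0$ there is $A_\eta\geq1$ such that, for all $x$ and all $A_\eta k^{3/2}\le E\le k^2$,
\[
\big\|\big(\varphi(h/E)-\varphi(h_x/E)\big)\delta_x\big\|_{L^2}^2\le\eta\,kE .
\]
In particular, $\|\rho_P-n\|_{L^\infty}=o(k^3)$.
\end{lemma}

\begin{proof}
Only case (I) needs a proof. Given $\delta>0$, choose $\tilde\varphi\in C_c^\infty(\R)$ with
$|\varphi-\tilde\varphi|\le C\1_{[-\delta,\delta]}+\delta\ee^{-|\lambda|/2}$. By Lemma~\ref{lem:dos}, replacing
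$\varphi$ by $\tilde\varphi$ causes an error whose squared norm is $O(\delta kE)$.

For non-real $z$ with $|z|\lesssim k^2$, put $s=k/|\operatorname{Im}z|$. The function $(h_x-z)^{-1}\delta_x$ is the
periodization of a function bounded by $\ee^{-c|y-x|/s}/|y-x|$. Since
$|\kappa^2(y)-\kappa^2(x)|\lesssim\dist(x,y)$, the resolvent identity gives
\[
\big\|\big((h-z)^{-1}-(h_x-z)^{-1}\big)\delta_x\big\|_{L^2}\lesssim\frac{k^2}{|\operatorname{Im}z|}\,(s^{3/2}+s^2).
\]
The Helffer--Sj\"ostrand formula \cite[Ch.~8]{DS} then yields
\[
\big\|\big(\tilde\varphi(h/E)-\tilde\varphi(h_x/E)\big)\delta_x\big\|_{L^2}\le C_\delta\,\frac{k^3}{E^2}\sqrt{kE}.
\]
This proves the first claim. For the second, take $E=k^2$ and $\varphi=\1_{(-\infty,0)}$ on $[-\max\kappa^2,\infty)$.
\end{proof}

\subsection{Particles and holes}

We now work in Fock space, with field operators $\psi_x$. Let $\Omega$ be the Slater determinant of $P$. Put
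\[
a_x(t)=\psi(G_t^+\delta_x),\qquad b_x(t)=\psi^*(G_t^-\delta_x),\qquad B_x(t)=b_x(t)a_x(t),
\]
and omit $t$ when $t=0$. Then $\psi_x=a_x+b_x^*$ and $a_x\Omega=b_x\Omega=0$. Moreover,
$\dG(K_f(t))=\int f(x)B_x(t)^*\dd x$. Colons denote normal ordering with respect to $\Omega$, so that
$\no{\dG(M)}=\dG(M)-\Tr PM$.

Take a real eigenbasis $(\phi_j)$ of $h$, with $\omega\phi_j=\omega_j\phi_j$. Let $c_j=\psi(\phi_j)$ if $\phi_j$
lies in the range of $P^\perp$, and $c_j=\psi^*(\phi_j)$ otherwise. Define
\[
\cN=\sum_jc_j^*c_j,\qquad\HH=\sum_j\omega_jc_j^*c_j .
\]
Then
\begin{equation}\label{eq:kin}
\dG(h)=-\Tr h_-+\HH-k\cN .
\end{equation}
We call a quadratic form $\mathcal R$ \emph{negligible} if, for every $\eps>0$ and all $k\ge k_\eps$,
\[
\pm\mathcal R\le\eps(\HH+N\log k).
\]
Here $N$ is still the number fixed in Section~\ref{sec:conformal}.

\begin{lemma}[Negligible one-body terms]\label{lem:negl}
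The following are negligible:
\begin{enumerate}[label=(\roman*)]
\item $k\cN$; more precisely, $k\cN\le\eps\HH+CN/\eps$ for $1/k\le\eps\le1$;
\item $\no{\dG(M)}$, if $M=M^*$ and either $\|M\|=o(k)$, or $\|M\|\lesssim k$ and $[M,P]=0$;
\item $\no{\dG(w\circ P)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $O(k^2|\Lambda|/\eps)$ modes with $\omega_j\le k/\eps$. This gives (i).

The part of $\dG(M)$ that annihilates a particle--hole pair is $\sum_jc_j\psi(P^\perp M\phi_j)$, where the sum runs
over holes. Anticommuting the two factors and applying Cauchy--Schwarz, we find
\begin{equation}\label{eq:onebody}
\pm\no{\dG(M)}\le\|M\|\cN+\eps\HH+\eps^{-1}\|P^\perp MP\omega^{-1/2}\|_2^2 .
\end{equation}
By \eqref{eq:G} and \eqref{eq:m}, $\Tr P\omega^{-1}\lesssim k|\Lambda|\log k$. So the last norm squared is
$O(k^{-2}\|M\|^2N\log k)$, and (ii) follows.

For (iii), fix a small $\eta>0$. Let $\varphi$ be a smooth step function, equal to $1$ on $(-\infty,-1]$ and to $0$ on
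$[1,\infty)$. Put $\tilde P=\varphi(h/\eta k^2)$ and $\tilde\Sigma=w^s\circ\tilde P$, with $s=\eta k^{-2}$.
Lemma~\ref{lem:dos} gives $|(P-\tilde P)(x,y)|\lesssim\eta k^3$. By \eqref{eq:schur},
$\|w\circ(P-\tilde P)\|\lesssim\eta^{1/3}k$. Schur's test gives $\|(w-w^s)\circ\tilde P\|\lesssim\eta k$. Hence
\[
\|w\circ P-\tilde\Sigma\|\lesssim\eta^{1/3}k,\qquad\|\tilde\Sigma\|\lesssim k .
\]

Next, $\|[\nabla,h]\|\lesssim k^2$, and the Fourier representation of $\varphi$ gives
$\|[\nabla,\tilde P]\|\lesssim1/\eta$. Since $\tilde P$ commutes with $h$,
\[
[h,\ee^{ip\cdot x}\tilde P\ee^{-ip\cdot x}]=-2i\,\ee^{ip\cdot x}[p\cdot\nabla,\tilde P]\,\ee^{-ip\cdot x}.
\]
So \eqref{eq:ws} implies $\|[h,\tilde\Sigma]\|\le C_\eta k^2$. If $h\phi_j=-E_j\phi_j$ with $E_j>0$, then
$P^\perp\tilde\Sigma\phi_j=(h+E_j)^{-1}P^\perp[h,\tilde\Sigma]\phi_j$. Combined with
$\|\tilde\Sigma\|\lesssim k$, this gives $\|P^\perp\tilde\Sigma\phi_j\|\le C_\eta k^2/\omega_j$. Therefore
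\[
\|P^\perp\tilde\Sigma P\omega^{-1/2}\|_2^2\le C_\eta k^4\Tr P\omega^{-3}\le C_\eta N .
\]
For $M=w\circ P$, the last term of \eqref{eq:onebody} is thus at most
$\eps^{-1}(C\eta^{2/3}N\log k+C_\eta N)$. It remains to choose $\eta$ small in terms of $\eps$.
\end{proof}

\begin{corollary}[Stability of the exchange energy]\label{cor:exchange}
If $0\le\gamma\le1$ and $\Tr h\gamma\le-\Tr h_-+O(N)$, then $X(\gamma)=c_{\rm D}\int n^{4/3}+o(N\log k)$.
In particular, this holds for $\gamma=P$.
\end{corollary}

\begin{proof}
Take expectations in the quasi-free state with density matrix $\gamma$. By \eqref{eq:kin} and
Lemma~\ref{lem:negl}(i), $\langle\HH\rangle=O(N)$ and $k\langle\cN\rangle=O(N)$. We have
\[
X(\gamma)=X(P)+\langle\no{\dG(w\circ P)}\rangle+X(\gamma-P).
\]
The middle term is $o(N\log k)$. Hardy's inequality gives $|w(\cdot-y)|\lesssim k-\Delta/k\lesssim k+\omega/k$.
Also $(\gamma-P)^2\le P^\perp\gamma P^\perp+P(1-\gamma)P$. Hence
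$|X(\gamma-P)|\lesssim\langle k\cN+\HH/k\rangle=O(N)$.

So $X(\gamma)=X(P)+o(N\log k)$. By Lemma~\ref{lem:ref} we may take $\gamma=P_*$ here, and this evaluates $X(P)$.
\end{proof}

The next estimate controls the annihilation of particle--hole pairs by the kinetic energy, with no loss in the
volume. Below, $\langle\cdot\rangle$ is the expectation in a normalized state $\Psi$.

\begin{lemma}[Pair annihilation]\label{lem:pair}
For $0\le t_1<t_2\le\infty$, with $B_x(\infty)=0$,
\[
\int\big\|\big(B_x(t_1)-B_x(t_2)\big)\Psi\big\|^2\dd x\lesssim\Big(k+\int_{t_1}^{t_2}m\Big)\langle\HH\rangle .
\]
\end{lemma}

\begin{proof}
We have $\partial_tB_x=b_x\dot a_x-a_x\dot b_x$. Let $\alpha(t)^2=\int\|\dot a_x(t)\Psi\|^2\dd x$ and
$\beta(t)^2=\int\|\dot b_x(t)\Psi\|^2\dd x$. Then
\[
\alpha(t)^2+\beta(t)^2=\sum_j\omega_j^2\ee^{-2t\omega_j}\|c_j\Psi\|^2,\qquad
\int_0^\infty(\alpha^2+\beta^2)=\tfrac12\langle\HH\rangle .
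\]
Since $\omega_j\lesssim k^2$ for holes, we also have $\beta(t)^2\lesssim k^2\langle\HH\rangle$.

The squared operator norms of $b_x(t)$ and $a_x(t)$ obey the bounds \eqref{eq:G}. By Minkowski's inequality, the
square root of the left side in the lemma is at most a constant times
\[
\int_{t_1}^{t_2}\sqrt m\,(\alpha+\beta)\dd t+\int_0^{k^{-2}}t^{-3/4}\beta\dd t .
\]
Apply Cauchy--Schwarz to the first integral. The second is $O(\sqrt{k\langle\HH\rangle})$.
\end{proof}

\section{The lower bound}\label{sec:lower}

Write $\mathsf L=\log k$ and introduce the momentum scales
\[
p_0=k^{1/2}\mathsf L^{1/3},\qquad p_1=k^{1/2}\mathsf L,\qquad p_2=k\,\mathsf L^{-1/3}.
\]
We split
\[
w=u+Y-\frac{4\pi}{k^2|\Lambda|},\qquad u=w^{k^{-2}},\qquad Y=4\pi\int_0^{k^{-2}}\ee^{s\Delta}\delta_0\dd s .
\]
Then $0\le\hat u(p)\le4\pi/|p|^2$ and $u(0)\lesssim k$. Moreover $Y\ge0$, $\hat Y\ge0$ and
$\|Y\|_{L^1}=4\pi/k^2$. The constant changes $W_w$, $X(P)$ and the norm of $w\circ P$ by $O(k)$, $O(k)$ and $O(k^{-2})$.
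We therefore ignore it.

Let $u_>$ be the part of $u$ with frequencies $|p|>p_1$, and set
\[
v=u_>+Y,\qquad\cV=\frac12\iint v(x-y)B_x^*B_y^*\dd x\dd y .
\]
Note that $\|\hat v\|_\infty\lesssim p_1^{-2}$ and $\|v\|_{L^2}^2\lesssim p_1^{-1}$.

\subsection{Reduction to the pair term}

\begin{lemma}[First square]\label{lem:first}
On the $N$-particle space, $H\ge-\Tr h_--X(P)+\HH+\cV+\cV^*+\mathcal R$, where $\mathcal R$ is negligible.
\end{lemma}

\begin{proof}
\textbf{Step 1: the smooth part.}
Write $u(x-y)=\sum_\alpha\lambda_\alpha f_\alpha(x)f_\alpha(y)$. Here the $f_\alpha$ are the $L^2$-normalized
cosines and sines with frequencies $p_\alpha$, and $\lambda_\alpha=\hat u(p_\alpha)$. With
$\nu_\alpha=\dG(f_\alpha)-\int f_\alpha n$, we have
\[
W_u=\frac12\sum_\alpha\lambda_\alpha\nu_\alpha^2-\frac12u(0)\dG(1).
\]
Put $K_\alpha=K_{f_\alpha}$, $t_1=k^{-3/2}\mathsf L^{-3}$ and $t_2=k^{-3/2}\mathsf L$. Define
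\[
\tilde K_\alpha=\begin{cases}0,&|p_\alpha|\le p_0,\\
K_\alpha(t_1)-K_\alpha(t_2),&p_0<|p_\alpha|\le p_1,\\
K_\alpha,&|p_\alpha|>p_1,\end{cases}
\qquad\quad\tilde B_\alpha=\dG(\tilde K_\alpha^*).
\]
The operator $Z=\tilde B_\alpha-\tilde B_\alpha^*$ is anti-self-adjoint, so $(\nu_\alpha-Z)(\nu_\alpha+Z)\ge0$.
Expanding this product gives
\begin{gather*}
\nu_\alpha^2\ge\dG(M_\alpha)+\tilde B_\alpha^2+\tilde B_\alpha^{*2}-2\tilde B_\alpha^*\tilde B_\alpha,\\
M_\alpha=-[f_\alpha,\tilde K_\alpha^*-\tilde K_\alpha]-[\tilde K_\alpha^*,\tilde K_\alpha].
\end{gather*}
One checks that $\Tr PM_\alpha=\|K_\alpha\|_2^2-\|K_\alpha-\tilde K_\alpha\|_2^2$, and that
$\frac12\sum\lambda_\alpha\|K_\alpha\|_2^2-\frac12u(0)\Tr P=-X_u(P)$. With
$M=\frac12\sum\lambda_\alpha M_\alpha-\frac12u(0)$, we obtain
\begin{equation}\label{eq:Wu}
\begin{split}
W_u\ge{}&-X_u(P)-\frac12\sum_\alpha\lambda_\alpha\|K_\alpha-\tilde K_\alpha\|_2^2+\no{\dG(M)}\\
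&+\frac12\sum_\alpha\lambda_\alpha(\tilde B_\alpha^2+\tilde B_\alpha^{*2})
-\sum_\alpha\lambda_\alpha\tilde B_\alpha^*\tilde B_\alpha .
\end{split}
\end{equation}
We estimate these terms in turn.

By \eqref{eq:fsum}, the modes with $|p_\alpha|\le p_0$ contribute $O(k^2p_0^2|\Lambda|)=O(N\mathsf L^{2/3})$ to the
first sum. For $p_0<|p_\alpha|\le p_1$ we use $(1-\ee^{-s})^2\le s$, \eqref{eq:fsum} and \eqref{eq:G} to get
\[
\|K_\alpha-\tilde K_\alpha\|_2^2\lesssim t_1k^3|p_\alpha|^2+k/t_2 .
\]
These modes contribute $O\big((t_1k^3p_1^3+kp_1/t_2)|\Lambda|\big)=O(N)$.

If $\tilde K_\alpha$ were equal to $K_\alpha$ for all $\alpha$, a direct computation would give
\[
M=-\Sigma+\tfrac12\big(P\Sigma P+P^\perp\Sigma P^\perp-u(0)P^\perp\big),\qquad\Sigma=u\circ P .
\]
The modes with $|p_\alpha|\le p_1$ change this by an operator of norm $O(p_1)=o(k)$. By Lemma~\ref{lem:negl}(ii),
$\no{\dG(M)}$ equals $-\no{\dG(u\circ P)}$ up to a negligible term.

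For the modes with $|p_\alpha|>p_1$, the fourth term of \eqref{eq:Wu} is the part of $\cV+\cV^*$ that comes from $u_>$.
By Bessel's inequality and Lemma~\ref{lem:pair}, the last term is
$O(p_1^{-2}k\mathsf L\langle\HH\rangle)=O(\langle\HH\rangle/\mathsf L)$.

It remains to treat these two terms for $p_0<|p_\alpha|\le p_1$. Summing over this range only, Lemma~\ref{lem:pair} and
\eqref{eq:fsum} give
\[
\sum\|\tilde B_\alpha\Psi\|^2\lesssim k\log\mathsf L\,\langle\HH\rangle,\qquad
\sum\lambda_\alpha^2\|\tilde K_\alpha\|_2^2\lesssim k^2|\Lambda|\log\mathsf L .
\]
Computing $[\tilde B_\alpha,\tilde B_\alpha^*]$ shows that
$\|\tilde B_\alpha^*\Psi\|\le\|\tilde B_\alpha\Psi\|+\|\tilde K_\alpha\|_2$. So the expectations of both terms are bounded
by a constant times
\[
\mathsf L^{-2/3}\log\mathsf L\,\langle\HH\rangle+\log\mathsf L\,\sqrt{N\langle\HH\rangle},
\]
which is negligible.

\textbf{Step 2: the singular part.}
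Let $d=\rho_P-n$. Wick's theorem gives
\begin{align*}
W_Y={}&\frac12\int d\,(Y*d)-X_Y(P)+\no{\dG(Y*d-Y\circ P)}\\
&+\frac12\iint Y(x-y)\,\no{\psi_x^*\psi_x\psi_y^*\psi_y}\dd x\dd y .
\end{align*}
The first term is non-negative. By Lemma~\ref{lem:freeze}, $\|Y*d\|_{L^\infty}=o(k)$, so $\no{\dG(Y*d)}$ is negligible.

With $J_x=a_x^*a_x-b_x^*b_x$, the last term equals
\[
\frac12\iint Y(x-y)\Big(B_x^*B_y^*+B_xB_y+2B_x^*B_y+2B_x^*J_y+2J_yB_x+\no{J_xJ_y}\Big)\dd x\dd y .
\]
The first two summands give the part of $\cV+\cV^*$ that comes from $Y$. The third gives a non-negative operator, since
$\hat Y\ge0$. For the others we use $\|b_x\|^2\lesssim k^3$:
\begin{align*}
\langle\no{J_xJ_y}\rangle&\ge\|a_ya_x\Psi\|^2-Ck^3\big(\|a_x\Psi\|^2+\|a_y\Psi\|^2\big),\\
|\langle B_x^*J_y\rangle|&\lesssim k^{3/2}\|a_ya_x\Psi\|\,\|a_y\Psi\|+k^3\|a_x\Psi\|\,\|b_y\Psi\| .
\end{align*}
Since $Y\ge0$, the terms containing $\|a_ya_x\Psi\|$ can be combined by Young's inequality. The total is at least
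$-Ck^3\|Y\|_{L^1}\cN=-Ck\cN$.

To finish, add the two steps and \eqref{eq:kin}, and apply Lemma~\ref{lem:negl}(i) and (iii).
\end{proof}

\subsection{A square with cubic operators}

Let $E_2=\langle\cV\Omega,\HH^{-1}\cV\Omega\rangle$ be the second-order energy of the pair term.

\begin{lemma}[Second square]\label{lem:second}
There is a negligible $\mathcal R$ such that, for every $\theta>0$,
\[
\theta\HH+\cV+\cV^*\ge-\theta^{-1}(E_2+\mathcal R).
\]
\end{lemma}

\begin{proof}
There are finitely many hole modes and $v\in L^2$. We may therefore restrict $\cV$ to finitely many particle modes and
remove this restriction at the end. The bounds below do not depend on it. Define
\[
\cT=\frac12\int_0^\infty\!\iint v(x-y)B_x(t)^*B_y(t)^*\dd x\dd y\dd t,\qquad T_j=[c_j,\cT].
\]
Then $\sum_j\omega_jc_j^*T_j=[\HH,\cT]=\cV$ and $\sum_j\omega_j\|T_j\Omega\|^2=E_2$. Expanding
$\sum_j\omega_j(\theta c_j+T_j)^*(\theta c_j+T_j)\ge0$ gives
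\[
\theta\HH+\cV+\cV^*\ge-\theta^{-1}\sum_j\omega_jT_j^*T_j .
\]

Let $\partial_i$ denote the fermionic derivative with respect to $c_i^*$, so that $T_j=\partial_j\cT$. If $T$ is a
homogeneous cubic polynomial in the $c_i^*$, Wick's theorem reads
\[
T^*T=\|T\Omega\|^2-\frac12\sum_{i,l}(\partial_l\partial_iT)(\partial_l\partial_iT)^*
+\sum_i(\partial_iT)(\partial_iT)^*-TT^* .
\]
We drop the two negative terms. It remains to show that the form
\[
\langle\mathcal R\rangle=\sum_{i,j}\omega_j\|(\partial_i\partial_j\cT)^*\Psi\|^2
\]
is negligible. Its square root is a seminorm of $\cT$. We may thus estimate separately each $t$, and each of the twelve
ways in which the two derivatives act on the four fields. By symmetry, assume that $\partial_j$ acts at $x$.

\textbf{Case 1: $\partial_i$ also acts at $x$.}
The remaining fields form the vector $Z_x=\int v(x-y)B_y(t)\Psi\dd y$. By \eqref{eq:G},
\[
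\Tr K_f(t)^*\big(\omega K_f(t)+K_f(t)\omega\big)\le t^{-1}\|K_f(t/2)\|_2^2\lesssim t^{-1}m(t)\|f\|_{L^2}^2 .
\]
This inequality extends to Hilbert-space valued $f$. We apply it to $f(x)=Z_x$ and use Lemma~\ref{lem:pair}. The square
of the seminorm at time $t$ is then at most
\[
C\,\frac{m(t)}t\,\|\hat v\|_\infty^2\,k\mathsf L\,\langle\HH\rangle .
\]

\textbf{Case 2: $\partial_i$ acts at $y$.}
Let $c_x(t)$ and $c_y'(t)$ be the two remaining annihilation fields. Bessel's inequality in $(i,j)$ bounds the square of
the seminorm by
\[
\sup_j\omega_j\ee^{-2t\omega_j}\iint v(x-y)^2\|c_x(t)c_y'(t)\Psi\|^2\dd x\dd y .
\]
If $j$ runs over particles, the supremum is at most $1/t$ and $c_x(t)=b_x(t)$. If $j$ runs over holes, the supremum is
$O(\min\{k^2,1/t\})$ and $c_x(t)=a_x(t)$. In both cases, estimate $c_x(t)$ in norm by \eqref{eq:G}. This gives the bound
\[
C\Big(\frac{m(t)}t+k^2t^{-3/2}\1_{t\le k^{-2}}\Big)\|v\|_{L^2}^2\langle\cN\rangle .
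\]

We take square roots, integrate over $t$ and use \eqref{eq:m}. The result is
\[
0\le\mathcal R\lesssim k^2\mathsf L^3p_1^{-4}\,\HH+k\mathsf L^2p_1^{-1}\,\cN\lesssim\mathsf L^{-1}\HH+k\cN .\qedhere
\]
\end{proof}

\subsection{The second-order energy}

We will need the function $j(s)=\int_0^1\mu\,\ee^{-s\mu}\dd\mu$ and the integral
\begin{equation}\label{eq:I}
I=\int_0^\infty j(s)^2\dd s=\int_0^1\!\!\int_0^1\frac{\mu\mu'}{\mu+\mu'}\dd\mu\dd\mu'=\frac23(1-\log2).
\end{equation}

\begin{lemma}[The logarithm]\label{lem:E2}
We have $E_2\le(3\cGB+o(1))N\log k$.
\end{lemma}

\begin{proof}
Let $\Pi_t\ge0$ be the operator on $L^2(\Lambda)$ with kernel $G_t^+(x,y)G_t^-(y,x)$, summed over spins. Thus
$\langle f,\Pi_tf\rangle=\|K_f(t/2)\|_2^2$. Wick's theorem gives $E_2=\frac12\int_0^\infty(\cD_t-\mathcal X_t)\dd t$, with
\begin{align*}
\cD_t(v)&=\Tr\big[(G_t^+\otimes G_t^+)\,v\,(G_t^-\otimes G_t^-)\,v\big]=\Tr(v\Pi_tv\Pi_t),\\
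\mathcal X_t(v)&=\Tr\big[(G_t^+\otimes G_t^+)\,v\,(G_t^-\otimes G_t^-)\,\mathrm{Ex}\,v\big].
\end{align*}
Here $\mathrm{Ex}$ exchanges the two particles. In the two-particle traces $v$ acts by multiplication by $v(x-y)$; next to
$\Pi_t$ it acts by convolution. Both $E_2^{1/2}$ and $\cD_t^{1/2}$ are seminorms of $v$. Moreover,
\begin{equation}\label{eq:crude}
|\mathcal X_t(v)|\le\cD_t(v)\lesssim m(t)^2\|v\|_{L^2}^2|\Lambda| .
\end{equation}

\textbf{Step 1: high frequencies and exchange.}
Let $v_1$ be the part of $u$ with frequencies $p_1<|p|\le p_2$. Then $\|v-v_1\|_{L^2}^2\lesssim1/p_2$. By \eqref{eq:crude}
and \eqref{eq:m}, $E_2(v-v_1)\lesssim N\mathsf L^{1/3}$.

Expand both factors $v_1$ in $\mathcal X_t(v_1)$ in plane waves. Since $\Tr[(A\otimes A')\mathrm{Ex}]=\Tr AA'$, each term
is a single one-particle trace, and is bounded by $\Tr G_t^-$. Hence
\[
\int_0^\infty|\mathcal X_t(v_1)|\dd t\lesssim p_2^2|\Lambda|\int_0^\infty m\lesssim N\mathsf L^{1/3}.
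\]
It remains to bound $\frac12\int\cD_t(v_1)\dd t$.

\textbf{Step 2: localization in time and frequency.}
Let $v_R$ be any restriction of $v_1$ to frequencies $R\le|p|<2R$. By \eqref{eq:fsum}, the compression of $\Pi_t$ to these
frequencies has norm $O(k^2R)$. So $\cD_t(v_R)\lesssim k^4R|\Lambda|$. Summing square roots over dyadic $R$, we see that
the part of $v_1$ with $|p|\le R$ obeys the same bound. In particular, the times $t\le k^{-2}$ contribute $O(N)$.

Fix $A\ge1$ and $\eta>0$. Let $A_\eta$ be given by Lemma~\ref{lem:freeze} for the two functions $\1_{\lambda<0}\ee^{\lambda}$ and
$\1_{\lambda\ge0}\ee^{-\lambda}$. By \eqref{eq:crude}, the times $t\ge k^{-3/2}/A_\eta$ contribute $O(A_\eta N)$.

Now let $k^{-2}\le t\le k^{-3/2}/A_\eta$. The frequencies $|p|<1/(Akt)$ have $\cD_t\lesssim N/(At)$, by the bound just proved.
The frequencies $|p|>A/(kt)$ obey the same bound, by \eqref{eq:crude}. Let $v_t$ be the remaining part of $v_1$.

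\textbf{Step 3: the main term.}
Let $\hat\Pi_t(p;x)=\int\ee^{-ip\cdot(y-x)}\Pi_t(y,x)\dd y$. Then
\[
\cD_t(v_t)\le\|v_t\Pi_t\|_2^2=\int_\Lambda\frac1{|\Lambda|}\sum_p\hat v_t(p)^2\,|\hat\Pi_t(p;x)|^2\dd x .
\]
Replace $h$ by $h_x$ in both factors of $\Pi_t(y,x)$. By Lemma~\ref{lem:freeze} with $E=1/t$ and Cauchy--Schwarz, this changes
$\Pi_t(\cdot,x)$ by $O(\sqrt\eta\,k/t)$ in $L^1$. Therefore
\[
|\hat\Pi_t(p;x)|\le\frac q{|\Lambda|}\sum_{|\xi|<k_x\le|\xi+p|}\ee^{-t(|\xi+p|^2-|\xi|^2)}+C\sqrt\eta\,\frac kt .
\]
On the support of $\hat v_t$ we have $1\ll|p|\ll k$ and $tk|p|\in[1/A,A]$. Let $\mu$ be the cosine of the angle between $\xi$
and $p$. Up to relative errors $o(1)$, the vector $\xi$ ranges over a layer of thickness $|p|\mu_+$ along the sphere of radius
$k_x$, and the exponent is $-2tk_x|p|\mu$. Replacing the sum by an integral costs $O(k^2)=o(k/t)$. Hence
\[
|\hat\Pi_t(p;x)|\le\frac{q}{4\pi^2}k_x^2|p|\,j(2tk_x|p|)+\big(C\sqrt\eta+o(1)\big)\frac kt .
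\]
Using $\hat v_t\le4\pi/|p|^2$ and \eqref{eq:I}, we get
\[
t\,\cD_t(v_t)\le\frac{q^2I}{4\pi^4}\int k_x^3\dd x+\big(C_A\sqrt\eta+o(1)\big)N
=\big(12\cGB+C_A\sqrt\eta+o(1)\big)N .
\]
The integral of $\mathrm dt/(2t)$ over the times under consideration is at most $\frac14\log k$. Let $k\to\infty$, then
$\eta\to0$, and finally $A\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Apply Lemma~\ref{lem:first}, and then Lemma~\ref{lem:second} with $\theta=1-\eps$. The leftover term $\eps\HH$ absorbs the
negligible terms. For large $k$ this gives
\[
H\ge-\Tr h_--X(P)-(1-\eps)^{-1}E_2-\eps N\log k .
\]
Insert Lemma~\ref{lem:ref}, Corollary~\ref{cor:exchange} and Lemma~\ref{lem:E2}, and let $\eps\to0$.
\end{proof}

\section{The upper bound}\label{sec:upper}

Fix a small $\eps>0$, on which constants may now depend. Particles, holes and normal ordering refer in this section to the
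Slater determinant $\Omega_*$ of $P_*$. Set
\[
p_-=k^{1/2+2\eps},\qquad p_+=k^{1-\eps},\qquad\ell\asymp k^{-1/2-\eps},
\]
where $\ell$ is chosen so that cubes of side $(1+\eps)\ell$ tile $\Lambda$. We label these cubes by their centres $z$.

\subsection{Wave packets}

Choose a real function $\chi\in C_c^\infty\big((-\frac{1+\eps}2,\frac{1+\eps}2)^3\big)$ with
$\sum_{y\in\Z^3}\chi(\cdot+y)^2=1$. Then $\int\chi^2=1$ and $\int\chi^4\ge(1-\eps)^3$. For $\xi\in(2\pi/\ell)\Z^3$ and a
standard basis vector $e_\sigma$ of $\C^q$, let
\[
f_{z\xi\sigma}(x)=\ell^{-3/2}\chi\Big(\frac{x-z}\ell\Big)\ee^{i\xi\cdot(x-z)}e_\sigma .
\]
These functions are orthonormal. We call $\xi$ a \emph{hole} momentum in the cube $z$ if $|\xi|\le k_z-\eps p_-$, and a
\emph{particle} momentum if $k_z+\eps p_-\le|\xi|\le2k_z$.

\begin{lemma}[Adapted wave packets]\label{lem:packets}
There is an orthonormal family $\tilde f_{z\xi\sigma}$, indexed by the hole and particle momenta, such that the hole functions
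lie in the range of $P_*$, the particle functions lie in its kernel, and
\[
|\partial^\alpha(\tilde f_{z\xi\sigma}-f_{z\xi\sigma})(x)|\le C_{\alpha,M}\,k^{-M}(1+\dist(x,z))^{-M}
\qquad\text{for all }\alpha,M .
\]
In case {\rm(II)} the family is covariant under the translations of the tiling.
\end{lemma}

\begin{proof}
Consider case (I), and put $E=|\xi|^2/\kappa(z)^2$. The operator $\cA-E$ maps $\ee^{i\xi\cdot x}\phi((x-z)/\ell)$ to a function
of the same form. It increases the $C^j$ bounds of $\phi$ by a factor $O(k^2\ell+k/\ell)=O(k/\ell)$, at the cost of two
derivatives. Hence $\|(\cA-E)^Mf_{z\xi\sigma}\|\le C_M(k/\ell)^M$.

The distance from $E$ to $[(k-C)^2,(k+C)^2]$ is at least $ckp_-\ge ck^\eps\,k/\ell$. By \eqref{eq:sandwich}, projecting with $P_*$
(for holes) or with $1-P_*$ (for particles) changes $f_{z\xi\sigma}$ by $O(k^{-\infty})$ in $L^2$. By interpolation, the same is
true in every Sobolev norm.

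In case (II), apply instead a smooth Fourier cutoff to the ball of radius $\eps p_-/2$ around $\xi$. Since $\hat\chi$ is a Schwartz
function and $\ell p_-\ge ck^\eps$, the change satisfies the stated bound.

In both cases, orthonormalize each of the two families with the inverse square root of its Gram matrix. The power series of this
inverse square root preserves the bounds.
\end{proof}

In each cube we use only polynomially many of these functions. Consequently, replacing $\tilde f$ by $f$ in the formulas below changes
densities and their derivatives by $O(k^{-\infty})$, and energies by $O(k^{-\infty})|\Lambda|$. We make this replacement without further comment.

\subsection{The correlated state}

Let $a_{z\xi\sigma}^*=\psi^*(\tilde f_{z\xi\sigma})$ for particles, and $b_{z\xi\sigma}^*=\psi(\tilde f_{z\xi\sigma})$ for holes.
Let $\mathcal I_z$ be the set of triples $(\xi,\xi',p)$ of points of $(2\pi/\ell)\Z^3$ such that
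\begin{gather*}
p_-\le|p|\le p_+,\qquad|\xi-\xi'|\ge\eps k,\\
|\xi|,|\xi'|\le k_z-\eps|p|,\qquad|\xi+p|,|\xi'-p|\ge k_z+\eps|p| .
\end{gather*}
For such a triple, set
\[
\delta E=|\xi+p|^2+|\xi'-p|^2-|\xi|^2-|\xi'|^2\asymp k|p|,\qquad t_{\xi\xi'p}=-\frac{4\pi}{\ell^3|p|^2\,\delta E}.
\]
Define
\[
\cT_z=\frac12\sum_{\sigma,\sigma'}\sum_{\mathcal I_z}t_{\xi\xi'p}\;
a_{z,\xi+p,\sigma}^*b_{z\xi\sigma}^*\,a_{z,\xi'-p,\sigma'}^*b_{z\xi'\sigma'}^*,
\qquad\Phi_z=\cT_z\Omega_*,\qquad\theta_z=\|\Phi_z\| .
\]
Since $|\xi-\xi'|\gg p_+$, each monomial occurs exactly twice in $\cT_z$. The trial state is
\[
\Psi=\prod_z\frac{1+\cT_z}{(1+\theta_z^2)^{1/2}}\,\Omega_* .
\]
The factors are even and involve disjoint sets of modes. Thus $\Psi$ is a normalized product state with $N$ particles.

Let $\Phi_{z,R}$ be the part of $\Phi_z$ with $R\le|p|<2R$, for dyadic $R$. It involves only the $O(\ell^3k^2R)$ momenta within
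distance $2R$ of the sphere $|\xi|=k_z$. It follows that
\begin{equation}\label{eq:dyadic}
\|\Phi_{z,R}\|^2\lesssim\frac{\ell^3k^2}R,\qquad\|c_x\Phi\|^2\lesssim k^2R\,\|\Phi\|^2 ,
\end{equation}
where $c_x$ is $a_x$ or $b_x$, and $\Phi$ is any vector whose excitations lie in those modes. In particular,
\begin{equation}\label{eq:theta}
\theta_z^2\lesssim\ell^3k^2/p_-\lesssim k^{-5\eps}.
\end{equation}

Next, let
\[
\mathcal E_z=\frac{q^2}2\sum_{\mathcal I_z}\delta E\;t_{\xi\xi'p}^2 .
\]
The lattice spacing $2\pi/\ell$ is $o(|p|)$, and $|p|=o(k)$. We can therefore evaluate the sums over $\xi$ and $\xi'$ as in Step 3 of
Lemma~\ref{lem:E2}. Without the cutoffs involving $\eps$, the sum over $\xi$ becomes $(2\pi)^{-2}\ell^3k_z^2|p|\int_0^1\mu\dd\mu$, and
$\delta E$ becomes $2k_z|p|(\mu+\mu')$. The cutoffs remove a fraction of the resulting integral which tends to zero with $\eps$. Hence
\begin{equation}\label{eq:gain}
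\mathcal E_z\ge(1-\delta_\eps-o(1))\,\frac{q^2k_z^3\ell^3}{8\pi^4}\,I\log\frac{p_+}{p_-},
\qquad\sum_z\mathcal E_z\ge(1-\delta_\eps-o(1))\,3\cGB N\log k .
\end{equation}
Here and below, $\delta_\eps$ denotes quantities that tend to zero with $\eps$.

The one-body density matrix of $\Psi$ is $P_*+\delta\gamma$, where $\delta\gamma=\sum_z\delta\gamma_z$. By conservation of momentum and
spin in $\cT_z$, the operator $\delta\gamma_z$ is diagonal in the wave packets. Its eigenvalues sum to $2\theta_z^2/(1+\theta_z^2)$ over the
particles, and to the negative of this over the holes. Now $|f_{z\xi\sigma}|^2$ and $\|\nabla f_{z\xi\sigma}\|^2-|\xi|^2$ do not depend
on $\xi$. So $\delta\gamma_z$ has zero density, and
\begin{equation}\label{eq:kinup}
\Tr h\,\delta\gamma_z=\frac{\mathcal E_z}{1+\theta_z^2} .
\end{equation}
Thus the density $\tilde n$ of $\Psi$ is $n_*+O(k^{-\infty})$. By \eqref{eq:theta}, we also have
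$\|\delta\gamma\|_1\lesssim k^{3/2}|\Lambda|$ and $|\delta\gamma(x,y)|\lesssim k^{3/2}$.

Let $\Xi=\rho_\Psi^{(2)}-\tilde n\otimes\tilde n$, where the pair density $\rho^{(2)}_\Psi$ has integral $N(N-1)$. Then
\begin{equation}\label{eq:Wup}
\langle W_w\rangle=D(\tilde n-n)+\frac12\iint w(x-y)\,\Xi(x,y)\dd x\dd y .
\end{equation}
We normal order with respect to $\Omega_*$ and use the product structure. Terms that couple two cubes vanish, because the
$\delta\gamma_z$ have zero density and disjoint supports. This leaves
\[
\Xi=-|P_*(x,y)|^2-2\operatorname{Re}\overline{P_*(x,y)}\,\delta\gamma(x,y)+\sum_z\frac{\Xi_z'+\Xi_z''}{1+\theta_z^2},
\]
where
\[
\Xi_z'=2\operatorname{Re}\langle\Omega_*,B_xB_y\Phi_z\rangle,\qquad
\Xi_z''=\langle\Phi_z,\no{\psi_x^*\psi_x\psi_y^*\psi_y}\,\Phi_z\rangle .
\]

\begin{lemma}[Interaction energy]\label{lem:int}
We have
\[
\frac12\iint w\,\Xi\le-X(P_*)-(2-\delta_\eps-o(1))\sum_z\mathcal E_z+O(N).
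\]
In case {\rm(I)}, moreover,
\begin{equation}\label{eq:abs}
\iint\frac{\big|\Xi(x,y)+|P_*(x,y)|^2\big|}{\dist(x,y)}\dd x\dd y\lesssim k^{4-\eps}.
\end{equation}
\end{lemma}

\begin{proof}
The term linear in $\delta\gamma$ is at most $\|w\circ P_*\|\,\|\delta\gamma\|_1\lesssim k^{5/2}|\Lambda|$.

Each term of $\Xi_z''$ is a scalar product of two vectors, each obtained from $\Phi_z$ by applying two annihilation fields. The pair of
fields sits at $(x,y)$ on both sides, or at $(x,x)$ on one side and at $(y,y)$ on the other. We decompose $\Phi_z$ dyadically and bound one
field on each side by \eqref{eq:dyadic}. We then use $\int\|c_x\Phi_{z,R}\|^2\dd x\le4\|\Phi_{z,R}\|^2$, and the fact that the integral of
$\dist(x,y)^{-1}$ over a cube is $O(\ell^2)$. This gives
\[
\iint\frac{|\Xi_z''|}{\dist(x,y)}\lesssim\ell^2\cdot\ell^3k^4\log^2k=o(k^3\ell^3).
\]
The sum over the cubes is $o(N)$.

For $\Xi_z'$, define
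\[
\mathsf w(p)=\ell^{-6}\iint w(x-y)\chi(x/\ell)^2\chi(y/\ell)^2\ee^{ip\cdot(x-y)}\dd x\dd y .
\]
Since $\ell p_-\to\infty$, Parseval's identity gives $\mathsf w(p)=4\pi\ell^{-3}|p|^{-2}(\int\chi^4+o(1))$, uniformly for $|p|\ge p_-$.
The matrix element of $\frac12\iint wB_xB_y$ between a monomial of $\Phi_z$ and $\Omega_*$ is
$\mathsf w(p)-\delta_{\sigma\sigma'}\mathsf w(\xi+p-\xi')$. Its second term is $o(\mathsf w(p))$, because $|\xi-\xi'|\ge\eps k\gg|p|$. Hence
\[
\frac12\iint w\,\Xi_z'=-2\Big(\int\chi^4+o(1)\Big)\mathcal E_z .
\]
Together with \eqref{eq:theta}, this proves the first claim.

For \eqref{eq:abs}, bound three of the four fields in $\Xi_z'$ by \eqref{eq:dyadic}. This gives
\[
\sum_z\iint\frac{|\Xi_z'|}{\dist(x,y)}\lesssim\ell^{-3}\sum_R\ell^2(k^2R)^{3/2}\ell^{3/2}\Big(\frac{\ell^3k^2}R\Big)^{1/2}
\lesssim\ell^2k^4p_+\lesssim k^{4-3\eps}.
\]
Since $|P_*(x,y)|\lesssim k^3$ and $\int|P_*(x,y)|^2\dd y\lesssim k^3$, we have
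\begin{equation}\label{eq:hole}
\int\frac{|P_*(x,y)|^2}{\dist(x,y)}\dd y\lesssim k^4 .
\end{equation}
Also $\iint|\delta\gamma|^2/\dist\lesssim k^3\ell^2$. By Cauchy--Schwarz, the term linear in $\delta\gamma$ contributes $O(k^3)$ to \eqref{eq:abs}.
\end{proof}

\subsection{Fixing the density}

\begin{lemma}[Change of variables]\label{lem:moser}
In case {\rm(I)} there is a state $\Psi'$ with density $n$ such that
\[
\Big\langle\sum_jh_j\Big\rangle_{\Psi'}=\Big\langle\sum_jh_j\Big\rangle_\Psi+O(N),\qquad
\langle W_w\rangle_{\Psi'}=\frac12\iint w\,\Xi+O(N).
\]
The same holds with $\Omega_*$ in place of $\Psi$.
\end{lemma}

\begin{proof}
The density $\tilde n$ and the kinetic energy tensor $\tau$ of $\Psi$ satisfy \eqref{eq:local}, since $\delta\gamma$ contributes $O(k^{7/2})$
to $\tau$. We follow Moser \cite{Moser}. Solve $-\Delta\varphi=n-\tilde n$, put $n_s=\tilde n+s(n-\tilde n)$, and let $S=\mathrm{id}+\zeta$ be
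the time-one flow of the vector field $\nabla\varphi/n_s$. Then $S$ pushes $\tilde n$ forward to $n$.

Elliptic estimates and \eqref{eq:local} give
\[
\|\nabla\varphi\|_{L^\infty}+\|\nabla^2\varphi\|_{L^2}\lesssim k^2,\qquad\|\nabla^2\varphi\|_{L^\infty}\lesssim k^2\log k .
\]
Since $n_s\asymp k^3$ and $|\nabla n_s|\lesssim k^3$, it follows that
\[
\|\zeta\|_{L^\infty}+\|D\zeta\|_{L^2}\lesssim k^{-1},\qquad\|D\zeta\|_{L^\infty}\lesssim k^{-1}\log k .
\]
The Jacobian $\mathsf J=\tilde n/(n\circ S)$ satisfies $|\nabla\log\mathsf J|\lesssim1$. Let $\Psi'$ be obtained by applying to each particle
the unitary $\mathcal U$ defined by $(\mathcal Uf)\circ S=\mathsf J^{-1/2}f$.

We have $\|\nabla\mathcal Uf\|^2=\int|DS^{-T}(\nabla f-\frac12f\nabla\log\mathsf J)|^2$. Summed over the density matrix, the terms containing
$\nabla\log\mathsf J$ are bounded by $C\int(|\nabla\tilde n|+\tilde n)=O(k^3)$. So the kinetic energy changes by
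\[
-2\int\tau:D\zeta+O\big(k^5\|D\zeta\|_{L^2}^2+k^3\big)=-\frac25k^2\int\kappa^2n\operatorname{div}\zeta+O(k^3).
\]
The potential energy changes by $-k^2\int n\,\zeta\cdot\nabla\kappa^2+O(k^3)$. The main terms cancel, because
$n\nabla\kappa^2=\frac25\nabla(\kappa^2n)$.

Since $\Psi'$ has density $n$, we have $\langle W_w\rangle_{\Psi'}=\frac12\iint w(S(x)-S(y))\,\Xi(x,y)$. Moreover,
\[
|w(S(x)-S(y))-w(x-y)|\lesssim\frac{|\zeta(x)-\zeta(y)|}{\dist(x,y)^2}\lesssim\frac{\mathsf M(x)+\mathsf M(y)}{\dist(x,y)} ,
\]
where $\mathsf M$ is the Hardy--Littlewood maximal function of $|D\zeta|$; see \cite{Haj} for the last inequality. It satisfies
$\|\mathsf M\|_{L^2}\lesssim k^{-1}$ and $\|\mathsf M\|_{L^\infty}\lesssim k^{-1}\log k$. We use the first bound together with \eqref{eq:hole},
and the second together with \eqref{eq:abs}. The change of $\iint w\,\Xi$ is then $O(k^3)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
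In case (I), take the state $\Psi'$. In case (II), take $\Psi$. There $n_*=n$, so $\tilde n-n$ has mean zero, is periodic with respect to the
tiling, and has size $O(k^{-\infty})$. Hence $D(\tilde n-n)=O(k^{-\infty})|\Lambda|$ in \eqref{eq:Wup}.

In both cases, \eqref{eq:kinup} and Lemmas~\ref{lem:int} and~\ref{lem:moser} bound the energy by
\[
\Tr hP_*-X(P_*)-(1-\delta_\eps-o(1))\sum_z\mathcal E_z+O(N).
\]
Insert Lemma~\ref{lem:ref} and \eqref{eq:gain}. Then let $k\to\infty$, and finally $\eps\to0$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:profile} and~\ref{thm:gas}]
In any state with density $n$,
\[
\langle H_N\rangle=\langle H\rangle+k^2\int\kappa^2n+D(n).
\]
In case (II) this identity holds in every $N$-particle state, because $\kappa=1$ and $w$ has mean zero. Furthermore,
\[
\frac35k^2\int\kappa^2n=c_{\rm TF}\int n^{5/3},\qquad3\log k=\log\frac N{|\Lambda|}+O(1).
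\]
Both theorems now follow from Propositions~\ref{prop:lower} and~\ref{prop:upper}. For Theorem~\ref{thm:profile}, note that the lower bound
applies to mixed states and that the trial state is pure.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:corr}]
By Lemma~\ref{lem:ref}, and by Lemma~\ref{lem:moser} applied to $\Omega_*$, we have
\[
T_{\rm L}(n)=k^2\int\kappa^2n-\Tr h_-+O(N)=c_{\rm TF}\int n^{5/3}+O(N).
\]
So Corollary~\ref{cor:exchange} applies to $\gamma_n$, which gives the expansion of $E_{\rm x}$. Subtracting $T_{\rm L}$, $D$ and $E_{\rm x}$
from the expansion in Theorem~\ref{thm:profile} gives the limit for $E_{\rm c}$.
\end{proof}

\end{document}
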